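# Superdiffusive Central Limit Theorem for a tracer in a two-dimensional fluctuating fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the work of Alder and Wainwright, a tagged particle in a two-dimensional fluid at thermal equilibrium has been expected to have mean square displacement of order $t\sqrt{\log t}$. We prove this for a Brownian tracer advected by the Landau–Lifshitz Navier–Stokes equation with a fixed ultraviolet cut-off. The viscosity, the molecular diffusivity and the temperature $\vartheta$ are arbitrary positive constants. We show that
$$\mathbf E|X_t|^2\sim \frac{\sqrt{17}-1}{2\sqrt\pi}\;t\sqrt{\vartheta\log t},$$
and that the rescaled trajectory converges to Brownian motion. The ratio of the effective diffusivity to the effective viscosity tends to $(\sqrt{17}-1)/2$, as the renormalisation group of Forster, Nelson and Stephen predicts.

The proof rests on the splitting of the generator introduced by Cannizzaro, Moulard and Toninelli for the Stochastic Burgers Equation. For a fluid, the error in their ansatz is as large as the main term. We instead use the ansatz as a test function, and identify the constant by averaging correctors over many scales.

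## 1 Introduction

Momentum conservation gives a fluid a long memory. Alder and Wainwright [AW70] observed that the velocity autocorrelation of a tagged particle decays like $t^{-d/2}$, which is not integrable for $d=2$. The transport coefficients that determine this decay then diverge themselves. A self-consistent argument [WAG71] corrects the tail to $1/(t\sqrt{\log t})$, so the mean square displacement should be of order $t\sqrt{\log t}$.

Rigorous versions of this law concern particles in a Gaussian flow that is frozen or evolves linearly. In a fluid the flow is nonlinear, and its viscosity diverges at the same rate as the diffusivity of the particle. In this work we treat the coupled problem, without any weak coupling assumption.

Let $\mathbb T^2_L$ be the torus of side $L$, and let $\mathbb M=\{p\in\frac{2\pi}{L}\mathbb Z^2:0<|p|\le1\}$. Let $\Pi$ be the orthogonal projection onto divergence-free vector fields with Fourier support in $\mathbb M$. For $\nu,\kappa,\vartheta>0$ we consider
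$$
\begin{aligned}
\mathrm du&=\big(\nu\Delta u-\Pi\,\mathrm{div}(u\otimes u)\big)\mathrm dt+\sqrt{2\nu\vartheta}\,(-\Delta)^{1/2}\Pi\,\mathrm dW,\\
\mathrm dX_t&=u_t(X_t)\,\mathrm dt+\sqrt{2\kappa}\,\mathrm dB_t,\qquad X_0=0 .
\end{aligned}\tag{1.1}
$$
Here $W$ is a cylindrical Wiener process, $B$ is an independent planar Brownian motion, and $X$ is lifted to $\mathbb R^2$. This finite-dimensional system has global solutions, because the nonlinearity conserves energy. We start $u$ from its invariant law, the centred Gaussian measure with covariance $\vartheta\Pi$.

The one-loop analysis of [FNS77], which includes a passive scalar, gives the following equations for the viscosity and the diffusivity at length scale $e^\ell$:
$$
\partial_\ell\nu_\ell=\frac{\vartheta}{16\pi\nu_\ell},\qquad \partial_\ell\kappa_\ell=\frac{\vartheta}{4\pi(\nu_\ell+\kappa_\ell)} .\tag{1.2}
$$
Along this flow, $\kappa_\ell/\nu_\ell$ tends to the positive root $\zeta$ of $\zeta(1+\zeta)=4$. Accordingly, set
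$$
\zeta=\frac{\sqrt{17}-1}{2},\qquad D_{\rm eff}(t)=\zeta\sqrt{\frac{\vartheta\log t}{16\pi}} .
$$

### 1.1 The main results: mean square displacement and scaling limit

All limits are taken as $t\to\infty$, uniformly over $L\ge t^2$. In particular, one may send $L$ to infinity first.

**Theorem 1.1.** For all $\nu,\kappa,\vartheta>0$,
$$\mathbf E|X_t|^2=4t\,D_{\rm eff}(t)\,(1+o(1)).$$

The microscopic coefficients $\nu$ and $\kappa$ do not appear in the constant. The nonlinearity does: dropping $\nu_\ell$ from the second equation in (1.2) would replace $\zeta$ by $2$.

**Theorem 1.2.** The process $\big(X_{st}/\sqrt{2tD_{\rm eff}(t)}\big)_{s\in[0,1]}$ converges in law in $C([0,1],\mathbb R^2)$ to a standard Brownian motion. The characteristic functions of its finite-dimensional marginals, conditioned on $u_0$, converge in $L^2$ to the same limits.

The last result identifies $\zeta$ as the ratio of the relaxation rates of the tracer and of the fluid.

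**Theorem 1.3.** Fix $R>0$. Uniformly over $0\le s\le t$ and over $p\in\mathbb M$ with $|p|^2\le R/(tD_{\rm eff}(t))$,
$$
\mathbf E\,e^{\iota p\cdot X_s}=e^{-D_{\rm eff}(t)|p|^2s}+o(1),\qquad
\frac{\mathbf E\big[\hat u_s(p)\cdot\overline{\hat u_0(p)}\big]}{\mathbf E|\hat u_0(p)|^2}=e^{-\zeta^{-1}D_{\rm eff}(t)|p|^2s}+o(1).
$$

### 1.2 Relation with the literature and open directions

For a diffusion in the curl of the Gaussian free field, superdiffusivity was proved in [TV12]. The order $t\sqrt{\log t}$ was obtained up to $\log\log$ factors in [CHT22] and exactly in [CMOW25]. A quenched invariance principle was proved in [ABK24]. Bounds with $\log\log$ corrections are known when the flow solves a linear stochastic heat equation [FW24], and for the three-dimensional randomly oriented Manhattan lattice [Ng26]. In all these models the environment is frozen or Gaussian in space-time.

For nonlinear planar fluids, [LRY05] gives a $\log\log t$ lower bound on the diffusivity of a lattice gas, and [CK24, KRYZ25] study the stochastic Navier–Stokes equation at weak coupling. For the tracer in (1.1), standard arguments bound $\mathbf E|X_t|^2$ between orders $t$ and $t\log t$. We know of no earlier improvement of either bound, and of no limit theorem.

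The closest work in method is [CMT25], on the two-dimensional Stochastic Burgers Equation. It was extended to other nonlinearities in [CKM26] and to asymmetric exclusion in [Mo26]. From [CMT25] we take three ideas:

- the splitting $\mathcal A=\mathcal A^\sharp+\mathcal A^\flat$ of the antisymmetric part of the generator;
- the fact that the sharp part leads to a diagonal fixed point problem;
- the resulting ansatz for the resolvent.

That paper treats an anisotropic equation, and notes that the contraction it relies on is absent in isotropic models. Sections 4 and 5 replace this contraction. We also use truncation in the degree, as in [LQSY04], and the two-scale expansions with massive correctors that are classical in homogenisation.

We do not treat $\kappa=0$ or particle systems, and we do not obtain the pointwise decay of the velocity autocorrelation.

### Organization of the paper

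Section 2 describes the generator and outlines the proof. Section 3 constructs the ansatz, and Section 4 uses it to estimate the resolvent. Section 5 derives and solves the flow equation. Section 6 proves the theorems.

### Notations

Replacing $u_t$ by $\vartheta^{-1/2}u_{t/\sqrt\vartheta}$ and $X_t$ by $X_{t/\sqrt\vartheta}$, we may assume that $\vartheta=1$ and $L\ge t^{3/2}$. We set
$$\tau=\log t,\qquad N=\lceil\tau^5\rceil,\qquad \Gamma=e^{(\log\tau)^2}.$$
The parameter $T$ ranges over $[\tau^{c_0},\frac32\tau]$, where $c_0>0$ is fixed and as small as needed. Constants depend only on $\nu,\kappa,c_0$.

We write $A\lessapprox B$, or $A=\tilde O(B)$, if $|A|\le(\log\tau)^CB$. We write $A\approx B$ if $A\lessapprox B\lessapprox A$. A quantity is *negligible* if it is $O(\tau^{-k})$ for every $k$. For example, $\tau^C\Gamma^{-c}$ is negligible.

The symbol $\int\mathrm dq$ means $L^{-2}\sum_q$, taken over $\frac{2\pi}L\mathbb Z^2$ or a translate of it. We evaluate such sums only for explicit functions that vary on scales at least $e^{-T/2}/N$. Since $L\ge e^T$, they may then be replaced by $\int \mathrm d^2q/(2\pi)^2$ with negligible relative error.

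## 2 Preliminaries, novelties and roadmap

### 2.1 The generator in Fock space

A *particle* is a pair $a=(\sigma,p)$. It is either a fluid particle ($\sigma=\mathrm f$, $p\in\mathbb M$) or a tracer particle ($\sigma=\mathrm t$, $p\in\mathbb R^2$). We write $p_a$ for its momentum, and set $d_a=\nu$ for a fluid particle and $d_a=\kappa$ for a tracer. With $\hat p=p/|p|$, define
$$
z_{(\mathrm f,p)}=\frac1L\int u(x)\cdot\iota\hat p^\perp e^{\iota p\cdot x}\,\mathrm dx,\qquad z_{(\mathrm t,p)}=e^{\iota p\cdot X}.
$$

We work with real polynomials in these variables, of degree at most one in the tracer variables. A monomial stands for the Wick product of its fluid variables, times its tracer factor. Products of polynomials are always formal products.

The *sector* of $a=(\sigma,K)$ is spanned by the monomials of total momentum $K$ that contain no tracer if $\sigma=\mathrm f$, and one tracer if $\sigma=\mathrm t$. Let $\eta=u(X+\cdot)$ be the environment seen from the tracer. It is a stationary Markov process. An element of a tracer sector has the form $e^{\iota K\cdot X}F(\eta)$, and we give it the $L^2$ norm of $F$.

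Monomials are orthogonal, and $\partial_a=\partial/\partial z_a$ is the adjoint of multiplication by $z_a$. The Markov semigroup $P_s$ is a contraction on the closure of each sector. We denote the degree by $\mathcal N$.

Let $b\oplus c$ be the particle of momentum $p_b+p_c$ that is a tracer exactly when one of $b,c$ is. The generator acts on polynomials as
$$
\mathcal L=-\mathcal S+\mathcal A,\quad \mathcal A=\mathcal A_++\mathcal A_-,\quad
\mathcal S=\sum_ad_a|p_a|^2z_a\partial_a,\quad \mathcal A_+=\sum_aB_a\partial_a,\quad \mathcal A_-=-\mathcal A_+^*,
$$
where
$$B_a=\frac1{2L}\sum_{b\oplus c=a}v(b,c)\,z_bz_c .$$
The sum is over ordered pairs, and $v$ is symmetric. For $b=(\mathrm f,q)$, $c=(\sigma,r)$ and $p=q+r$,
$$
v(b,c)=\begin{cases}p\cdot\hat q^\perp,&\sigma=\mathrm t,\\ (p\cdot\hat q^\perp)(\hat p\cdot\hat r)+(p\cdot\hat r^\perp)(\hat p\cdot\hat q),&\sigma=\mathrm f,\ p\in\mathbb M,\end{cases}
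$$
and $v=0$ otherwise. In particular $|v|\le2|p|$.

To see this, note that $-\mathcal S$ generates the linear part of (1.1), and that $B_a$ is the nonlinear drift of $z_a$. This drift preserves Lebesgue measure and the energy, so the associated first-order operator $\mathcal A$ is skew-symmetric. It reverses the parity of the degree and raises the degree by at most one, and its raising part is $\mathcal A_+$. By skew-symmetry, the remaining part is $-\mathcal A_+^*$.

We also use symmetric kernels. A *configuration* is a tuple $\xi=(a_1,\dots,a_n)$, and $\sum_\xi$ means $\sum_n\frac1{n!}\sum_{a_1,\dots,a_n}$. Writing $f=\sum_\xi f(\xi)z_{a_1}\cdots z_{a_n}$, we have $\|f\|^2=\sum_\xi f(\xi)^2$ and
$$
(\mathcal A_+f)(\xi')=\frac1L\sum_{i<j}v(a_i,a_j)\,f(\xi'_{ij}),\tag{2.1}
$$
where $\xi'_{ij}$ is $\xi'$ with $a_i,a_j$ replaced by $a_i\oplus a_j$. We say that $\xi'$ arises from $\xi=\xi'_{ij}$ by a *splitting* $a\to(b,c)$. Splittings can be counted from either end:
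$$
\sum_{\xi'}\sum_{i<j}=\sum_\xi\sum_{a\in\xi}\frac12\sum_{b\oplus c=a}.\tag{2.2}
$$

Let $a=(\sigma,p)$ and $|q|\ge2|p|$, and let $\alpha$ be the angle between $p$ and $q$. Parametrise the splittings of $a$ by $\{b,c\}=\{(\mathrm f,q),(\sigma,p-q)\}$. Then
$$
\frac1{2L^2}\sum_{b\oplus c=a}\frac{v^2}{|p|^2}\,(\cdots)=\int\Big(m_\sigma(\alpha)+O\big(\tfrac{|p|}{|q|}\big)\Big)(\cdots)\,\mathrm dq,\qquad m_{\mathrm f}=\tfrac12\sin^22\alpha,\quad m_{\mathrm t}=\sin^2\alpha .\tag{2.3}
$$
The angular means are $\bar m_{\mathrm f}=\frac14$ and $\bar m_{\mathrm t}=\frac12$.

Our norms are
$$
\|f\|_\lambda^2=\langle f,(\lambda+\mathcal S)f\rangle,\qquad \|f\|_\pm^2=\langle f,\hat{\mathcal S}^{\pm1}f\rangle,\qquad \hat{\mathcal S}=e^{-T}+\mathcal S .
$$
A vector is called negligible if its norm $\|\cdot\|_-$ is negligible.

**Lemma 2.1.**

(a) Let $F_b$ have degree $n$ and lie in the sector of $b$, and let $G_b$ have degree $m$. Assume that the products $F_bG_b$ lie in one sector. Then
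$$\Big\|\sum_bF_bG_b\Big\|_-^2\le\binom{n+m}m\sum_b\min\big(\|F_b\|_-^2\|G_b\|^2,\ \|F_b\|^2\|G_b\|_-^2\big).$$
The binomial coefficient can be dropped if no particle occurs both in some $F_b$ and in some $G_{b'}$.

(b) If $\pi$ is an injective map of particles, $\mu>0$, and $f$ has degree at most $n$, then
$$\Big\|(\mu+\mathcal S)^{-1/2}\sum_c\beta_cz_c\partial_{\pi(c)}f\Big\|\le Cn\sup_c\frac{|\beta_c|}{(\mu+|p_c|^2)^{1/2}}\,\|f\|.$$

*Proof.* The tensors $F_b\otimes G_b$ lie in mutually orthogonal subspaces that are invariant under $\mathcal S\otimes1+1\otimes\mathcal S$. The product map intertwines this operator with $\mathcal S$ and has norm at most $\binom{n+m}{m}^{1/2}$. It is an isometry when the two families of particles are disjoint. This proves (a).

In (b), the kernel is a sum of at most $n$ terms, one for each position of $c$. Bound each term using $\mathcal S\ge d_c|p_c|^2$. ∎

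### 2.2 Correctors and running coefficients

Let $P$ be the projection onto degrees $2\le\mathcal N\le N$, and let $\mathcal R_\lambda$ be the inverse of $P(\lambda-\mathcal L)P$ on the range of $P$. In each sector this range is finite-dimensional. By skew-symmetry,
$$\|\mathcal R_\lambda f\|_\lambda^2=\langle f,\mathcal R_\lambda f\rangle .$$

For $p_a\ne0$ we define the current, the corrector and the *running coefficient*:
$$
J_a=\frac{B_a}{|p_a|},\qquad \chi_{a,\lambda}=\mathcal R_\lambda J_a,\qquad D_a(\lambda)=d_a+\langle J_a,\chi_{a,\lambda}\rangle=d_a+\|\chi_{a,\lambda}\|_\lambda^2 .
$$
The only monomial of degree one in the sector of $a$ is $z_a$. Writing $\chi^{(n)}$ for the component of degree $n$, we therefore have
$$
\mathcal L\chi_{a,\lambda}=\lambda\chi_{a,\lambda}-J_a-\big(D_a(\lambda)-d_a\big)|p_a|z_a+\mathcal A_+\chi_{a,\lambda}^{(N)}.\tag{2.4}
$$

### 2.3 Heuristics and roadmap

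This subsection is not used in the proofs.

The resolvent is governed by the operator equation $\mathcal H=-\mathcal A_-(\mathcal S+\mathcal H)^{-1}\mathcal A_+$. Following [CMT25], we keep only the splittings that create momenta much larger than all those present. The equation then becomes diagonal, and reduces to (1.2).

The difficulty is that this equation relates degree $n$ only to degree $n+1$. Multiplying the coefficients by $c$ in even degrees and by $1/c$ in odd degrees preserves (1.2). An error of order one at the microscopic scale can therefore persist at all scales. To find the constant, we must show that a slow particle has the same coefficient whether or not a second slow particle is present.

We proceed in four steps.

1. We use the ansatz as a test function. It shows that the true resolvent gains a factor $T^{-1/2}$ on functions with small momenta (Proposition 4.2).
2. The defect $\mu\chi_{a,\mu}$ of a corrector is concentrated near $\mathcal S=\mu$, apart from an explicit term. Averaging over well separated masses $\mu$ makes it small (Lemma 5.1).
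3. The averaged corrector factorises the two-particle resolvent (Proposition 5.3).
4. This gives a closed integral equation for the running coefficients, which we solve (Proposition 5.5).

## 3 Estimates on the generator acting in Fock spaces

### 3.1 Sharp and flat splittings

Fix $\varepsilon\in[e^{-T/2},e^{-T/4}]$, and set $[\xi]^2=\varepsilon^2+\sum_{a\in\xi}|p_a|^2$. A splitting $a\to(b,c)$ of $\xi$ is *sharp* if
$$N[\xi]\le|p_b|,\ |p_c|\le\tfrac12,$$
and *flat* otherwise. Restricting (2.1) accordingly gives $\mathcal A_+=\mathcal A_+^\sharp+\mathcal A_+^\flat$. We set $\mathcal A_-^\sharp=-(\mathcal A_+^\sharp)^*$ and $\mathcal A^\sharp=\mathcal A_+^\sharp+\mathcal A_-^\sharp$, and likewise for the flat part.

The result $\xi'$ of a sharp splitting is called a *sharp child*. In it, $b$ and $c$ are the two particles of strictly largest momentum. Hence $\xi'$ determines its parent, and the sharp part of (2.1) has at most one non-zero term. By (2.2), for any multiplier $G$ the operator $-\mathcal A_-^\sharp G\mathcal A_+^\sharp$ is again a multiplier:
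$$
\big(-\mathcal A_-^\sharp G\mathcal A_+^\sharp\big)(\xi)=\sum_{a\in\xi}\frac1{2L^2}\sum_{b\oplus c=a,\ \rm sharp}v(b,c)^2\,G(\xi').\tag{3.1}
$$

**Lemma 3.1.** Let $f$ have degree $n\le2N$.

(a) If $f$ is supported on $\{\hat{\mathcal S}\ge c\,\varepsilon^2\}$, then
$$\|\mathcal A_+^\flat f\|_-^2\lessapprox\sum_\xi f(\xi)^2\sum_{a\in\xi}\min\big(n|p_a|^2,\hat{\mathcal S}(\xi)\big).$$

(b) If $f$ is supported on sharp children, then $\|\mathcal A_\pm^\flat f\|_-\lessapprox\|f\|_+$.

(c) For every such $f$, whatever its support, $\|\mathcal A_\pm f\|_-^2\lessapprox(T+n)\|f\|_+^2$.

*Proof.* (a) Apply Cauchy–Schwarz in (2.1) with weights $\omega_i\omega_j$, where $\omega_i=\frac1n+|p_{a_i}|^2/\hat{\mathcal S}(\xi')$. These weights have bounded sum.

Consider a splitting with $|p_b|\ge|p_c|$. We have $|p_a|\le2|p_b|$ and $c\,\hat{\mathcal S}(\xi)\le\hat{\mathcal S}(\xi')\le C(\hat{\mathcal S}(\xi)+|p_b|^2)$. Therefore
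$$
\frac{v^2}{\omega_b}\le C\min\big(n|p_a|^2,\hat{\mathcal S}(\xi)\big),\qquad
\frac1{\omega_c\hat{\mathcal S}(\xi')}\le\frac C{|p_c|^2+\hat{\mathcal S}(\xi)/n}.
$$
If the splitting is flat, then either $|p_c|<N[\xi]$ or $\frac14\le|p_c|\le1$. Since $[\xi]^2\le C\hat{\mathcal S}(\xi)$, the last expression has integral at most $C\log N$ over these $p_c$. Now use (2.2).

(b) In a sharp child, all particles but two contribute at most $C\hat{\mathcal S}/N^2$ to $\mathcal S$ in total. So (a) gives the bound for $\mathcal A_+^\flat$.

For $\mathcal A_-^\flat$, by duality it suffices to bound the restriction of $\mathcal A_+^\flat w$ to sharp children $\xi'$. A flat splitting that produces such a $\xi'$ does not create its two largest particles. Hence $[\xi]$ and $[\xi']$ are comparable, and one of the created particles has momentum at most $C[\xi]/N$. Unweighted Cauchy–Schwarz and (2.2) bound the squared norm $\|\cdot\|_-^2$ of the restriction by $Cn^2N^{-2}\|w\|_+^2$.

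(c) Take $\varepsilon=e^{-T/2}$. Then (3.1) with $G=\hat{\mathcal S}^{-1}$ gives $\|\mathcal A_+^\sharp f\|_-^2\le CT\|f\|_+^2$. Part (a) gives $\|\mathcal A_+^\flat f\|_-^2\lessapprox n\|f\|_+^2$. The bound for $\mathcal A_-$ follows by duality. ∎

### 3.2 The diagonal fixed point and the ansatz

Set $g_{\mathrm f}(r)=\big(1+\frac1{8\pi}\log_+\frac1r\big)^{1/2}$ and $g_{\mathrm t}=\zeta g_{\mathrm f}$. Since $\zeta(1+\zeta)=4$, these functions solve (1.2):
$$
-r\,g_\sigma'(r)=\frac{\bar m_\sigma}{2\pi\,(g_{\mathrm f}(r)+g_\sigma(r))},\qquad 0<r<1.\tag{3.2}
$$

**Lemma 3.2.** The equation $\mathcal H=-\mathcal A_-^\sharp(\mathcal S+\mathcal H)^{-1}\mathcal A_+^\sharp$ is solved by a multiplier $\mathcal H(\xi)=\sum_{a\in\xi}|p_a|^2H_a(\xi)$ with $H_a\ge0$. For $a$ of species $\sigma$ and some $\theta=O(\log N)$,
$$\theta^{-1}g_\sigma([\xi])\le d_a+H_a(\xi)\le\theta\,g_\sigma([\xi]).$$

*Proof.* A sharp splitting multiplies $[\xi]$ by at least $N$, and none is possible once $N[\xi]>\frac12$. So (3.1) defines $\mathcal H$ by a finite recursion, along which we prove the bounds.

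If they hold for the children of $\xi$, then $H_a(\xi)\in[I/\theta,\theta I]$, where
$$
I=\frac1{2L^2}\sum_{b\oplus c=a,\ \rm sharp}\frac{v^2/|p_a|^2}{\sum_{(\sigma',p')\in\xi'}g_{\sigma'}([\xi'])|p'|^2}.
$$
Up to relative errors $O(1/N)$, we have $[\xi']=\sqrt2|q|$, and the denominator equals $(g_{\mathrm f}+g_\sigma)(\sqrt2|q|)\,|q|^2$. By (2.3) and (3.2),
$$I=\big(g_\sigma(\sqrt2N[\xi])-g_\sigma(2^{-1/2})\big)_++O(T/N).$$
Thus $g_\sigma([\xi])-C\log N\le I\le g_\sigma([\xi])-\frac12$, also when the sum is empty. The bounds for $\xi$ follow once $\theta\ge2d_a$ and $\theta d_a\ge C\log N$. ∎

Let $w$ have degree at most $3N/4$ and be supported on $\{\sum_a|p_a|^2\le\varepsilon^2\}$. The *ansatz* built on $w$ is
$$
\phi_k=\big((\mathcal S+\mathcal H)^{-1}\mathcal A_+^\sharp\big)^kw,\qquad \phi^{\rm o}=\sum_{k\ \rm odd}\phi_k,\qquad\phi^{\rm e}=\sum_{k\ge2\ \rm even}\phi_k .
$$
Since $\phi_k=0$ for $k>T$, both sums lie in the range of $P$. They are supported on sharp children.

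**Proposition 3.3.** Let $\mathcal E(w)=\langle w,\mathcal Hw\rangle$. Then $\mathcal E(w)\approx\sqrt T\,\langle w,\mathcal Sw\rangle$, and for $\lambda\le\varepsilon^2$,
$$
\|\phi^{\rm o}\|_\lambda+\|\phi^{\rm e}\|_\lambda+\|\mathcal A\phi^{\rm o}+\mathcal Hw\|_-+\|\mathcal A\phi^{\rm e}+\mathcal A_+^\sharp w\|_-\lessapprox\mathcal E(w)^{1/2}.
$$

*Proof.* The first claim follows from Lemma 3.2, since $g_\sigma([\xi])$ is of order $\sqrt T$ on the support of $w$.

The $\phi_k$ have disjoint supports. Indeed, a sharp child has a unique parent and never lies in $\{\sum_a|p_a|^2\le\varepsilon^2\}$. By the fixed point equation,
$$\mathcal A_+^\sharp\phi_k=(\mathcal S+\mathcal H)\phi_{k+1},\qquad \mathcal A_-^\sharp\phi_{k+1}=-\mathcal H\phi_k .$$
It follows that $\langle\phi_{k+1},(\mathcal S+\mathcal H)\phi_{k+1}\rangle=\langle\phi_k,\mathcal H\phi_k\rangle$. Summing over $k$ gives
$$\sum_{k\ge1}\langle\phi_k,\mathcal S\phi_k\rangle=\mathcal E(w).$$
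The same two relations give
$$\mathcal A^\sharp\phi^{\rm o}+\mathcal Hw=\mathcal S\phi^{\rm e},\qquad \mathcal A^\sharp\phi^{\rm e}+\mathcal A_+^\sharp w=\mathcal S\phi^{\rm o}.$$
On sharp children $\mathcal S\ge\varepsilon^2$, so the masses $\lambda$ and $e^{-T}$ are harmless. Lemma 3.1(b) bounds the flat parts. ∎

## 4 The resolvent and its ansatz

### 4.1 A priori bounds and a renormalised energy estimate

**Proposition 4.1.** If $\lambda=e^{-T}$ and $0<|p_a|^2\le\lambda$, then $D_a(\lambda)\approx\sqrt T$.

*Proof.* Take $\varepsilon=e^{-T/2}$ and $w=z_a/|p_a|$, and write $\chi=\chi_{a,\lambda}$. Then $\mathcal A_+w=J_a$ and $\mathcal E(w)\approx\sqrt T$. Lemma 3.1(a) gives $\|\mathcal A_+^\flat w\|_-\lessapprox1$.

For the upper bound, Proposition 3.3 gives $\|J_a+\mathcal A\phi^{\rm e}\|_-\lessapprox T^{1/4}$. The equation for $\chi$ gives $-\langle\mathcal A\phi^{\rm e},\chi\rangle=\langle\phi^{\rm e},(\lambda+\mathcal S)\chi\rangle$, because $\phi^{\rm e}$ has degree at least three and is orthogonal to $J_a$. Hence
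$$\|\chi\|_\lambda^2=\langle J_a,\chi\rangle\lessapprox T^{1/4}\|\chi\|_\lambda .$$

For the lower bound, $\chi$ is orthogonal to $\mathcal Hw$, which has degree one. So
$$
\mathcal E(w)=\langle J_a,\phi^{\rm o}\rangle=\langle(\lambda+\mathcal S)\chi,\phi^{\rm o}\rangle+\langle\chi,\mathcal A\phi^{\rm o}+\mathcal Hw\rangle\lessapprox\|\chi\|_\lambda\,\mathcal E(w)^{1/2}.\qquad∎
$$

Let $\mathcal W$ be the set of configurations with $\sum_a|p_a|^2\le e^{-T/2}$ and degree at most $3N/4$. Define
$$\|f\|_\star=T^{-1/4}\|1_{\mathcal W}f\|_-+\|1_{\mathcal W^c}f\|_- .$$

**Proposition 4.2.** Let $\lambda\in[Te^{-T},e^{-T/2}]$, and let $f,g$ be in the range of $P$. Then
$$\|\mathcal R_\lambda f\|_\lambda\lessapprox\|f\|_\star,\qquad|\langle g,\mathcal R_\lambda f\rangle|\lessapprox\|f\|_\star\|g\|_\star .$$

*Proof.* Let $F=\mathcal R_\lambda f$. Build the ansatz on $w=1_{\mathcal W}F$, with $\varepsilon=e^{-T/4}$. Pairing the equation for $F$ with $\phi^{\rm o}$ gives
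$$
\mathcal E(w)=\langle F,\mathcal Hw\rangle=\langle(\lambda+\mathcal S)F,\phi^{\rm o}\rangle+\langle F,\mathcal A\phi^{\rm o}+\mathcal Hw\rangle-\langle f,\phi^{\rm o}\rangle .
$$
Since $\phi^{\rm o}$ vanishes on $\mathcal W$, Proposition 3.3 yields $\mathcal E(w)^{1/2}\lessapprox\|F\|_\lambda+\|f\|_\star$. Also $e^{-T}\|w\|^2\le\|F\|_\lambda^2/T$. Therefore
$$\|1_{\mathcal W}F\|_+\lessapprox T^{-1/4}\big(\|F\|_\lambda+\|f\|_\star\big).$$
Splitting $g$ according to $\mathcal W$, we get $|\langle g,F\rangle|\lessapprox\|g\|_\star(\|F\|_\lambda+\|f\|_\star)$. The choice $g=f$ proves the first bound, and the second follows. ∎

### 4.2 High degrees and small momenta

**Lemma 4.3.** Let $\mu\in[e^{-T},e^{-T/2}]$, let $0<|p_a|^2\le\mu$, and let $\chi=\chi_{a,\mu}$.

(a) We have $\sum_{n\ge N/2}\|\chi^{(n)}\|_\mu^2\le e^{-\tau^2}$ and $\|\mathcal L\chi\|_-^2\lessapprox T^{3/2}$.

(b) For $e^{-T}\le r\le\sqrt\mu$, let $\chi^{[r]}$ be the restriction of $\chi$ to configurations that contain a particle of momentum at most $r$. Then
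$$\|\chi^{[r]}\|_\mu^2\le\tau^Cr^2/\mu .$$

*Proof.* (a) Let $F_n=\sum_{m>n}\|\chi^{(m)}\|_\mu^2$. By Proposition 4.1, $F_1\lessapprox\sqrt T$. For $n\ge2$, pair the equation with $\sum_{m>n}\chi^{(m)}$ and use Lemma 3.1(c). With $\Lambda=(\log\tau)^C$, this gives
$$F_{n+1}\le F_n=\langle\chi^{(n+1)},\mathcal A_+\chi^{(n)}\rangle\le\Lambda\sqrt{T+n}\,(F_{n-1}-F_{n+1}).$$
Iterating, $F_n\le CF_1\exp\big(-cn/(\Lambda\sqrt{T+n})\big)$. This gives the first bound. It also gives $\sum_nn\|\chi^{(n)}\|_\mu^2\lessapprox T$, so Lemma 3.1(c) gives the second.

(b) Let $|p_b|\le r$. Apply $\partial_b$ to the equation for $\chi$ and pair the result with $\partial_b\chi$. The projection $P$ becomes the projection onto degrees $1,\dots,N-1$, which fixes $\partial_b\chi$. Also $[\partial_b,\mathcal S]=d_b|p_b|^2\partial_b$ contributes with a favourable sign. By skew-symmetry of $\mathcal A$,
$$
\|\partial_b\chi\|_\mu\le\big\|(\mu+\mathcal S)^{-1/2}\big(\partial_bJ_a+[\partial_b,\mathcal A]\chi\big)\big\|,\qquad
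[\partial_b,\mathcal A]=\frac1L\sum_cv(b,c)\,z_c\partial_{b\oplus c}-B_b^* .
$$

There are three contributions to the right-hand side. That of $\partial_bJ_a$ is at most $CL^{-1}\mu^{-1/2}$. Since $|v(b,c)|\le2(\sqrt\mu+|p_c|)$, Lemma 2.1(b) bounds that of the sum over $c$ by $CNL^{-1}\|\chi\|\le\tau^CL^{-1}\mu^{-1/2}$. There are at most $CL^2r^2$ relevant particles $b$. So the squares of these two contributions sum to at most $\tau^Cr^2/\mu$.

For the third contribution, Cauchy–Schwarz gives
$$
\|B_b^*\chi\|^2\le Cr^2\int_{|q|\le2}\frac{\mathrm dq}{\mu+|q|^2}\sum_{c\oplus c'=b}(\mu+|p_c|^2)\|\partial_c\partial_{c'}\chi\|^2 .
$$
Summing over $b$ gives at most $Cr^2TN^2\|\chi\|_\mu^2$. The factor $(\mu+\mathcal S)^{-1/2}$ costs a further $\mu^{-1}$.

Finally,
$$\|\chi^{[r]}\|_\mu^2\le\sum_{|p_b|\le r}\langle\chi,z_b\partial_b(\mu+\mathcal S)\chi\rangle\le C\sum_{|p_b|\le r}\|\partial_b\chi\|_\mu^2 .\qquad∎$$

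We call *boundary terms* the terms that involve only components of correctors of degree at least $N/2$. The last term in (2.4) is an example. By Lemma 4.3(a) and Lemmas 2.1 and 3.1, all boundary terms below are smaller than any power of $1/t$.

## 5 The flow of the running coefficients

### 5.1 Averaging over masses

Set
$$
h=T^{7/8},\qquad I_T=[Te^{-T},e^{-T+h}],\qquad \ell=\lceil T^{3/4}\rceil,\qquad \mu_k=e^{-T+3h}\Gamma^{3k}\quad(0\le k\le\ell).
$$
Note that $\mu_\ell\Gamma\le e^{-T+4h}$. A particle is *slow* if $|p|^2\le\mu_0$. For a slow particle $a$ with $p_a\neq0$, define
$$
\bar\chi_a=\frac1\ell\sum_{k=1}^\ell\chi_{a,\mu_k},\qquad V_a=\frac1\ell\sum_{k=1}^\ell\mu_k\chi_{a,\mu_k},\qquad \bar D_a=\frac1\ell\sum_{k=1}^\ell D_a(\mu_k).
$$
By Proposition 4.1, $\bar D_a\approx\sqrt T$ and $\|\bar\chi_a\|\le\tau^C\mu_1^{-1/2}$. In particular $\lambda\bar\chi_a$ is negligible for $\lambda\in I_T$, because $\|\lambda\bar\chi_a\|_-\le\tau^Ce^{-h/2}$.

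Let $J_a^{\rm lo}$ be the restriction of $J_a$ to pairs of slow particles. It satisfies $\|J_a^{\rm lo}\|_-^2\le Ch$.

**Lemma 5.1.** Up to a negligible vector, $V_a=V_a'+V_a''$, where:

- $V_a'$ has degree two;
- no slow particle occurs in $V_a''$;
- both are supported on $\{\mathcal S\le e^{-T+4h},\ \mathcal N\le N/2\}$;
- $\|V_a'-J_a^{\rm lo}\|_-^2+\|V_a''\|_-^2\lessapprox T^{3/4}$.

*Proof.* Fix $k$, and write $\mu=\mu_k$ and $\chi=\chi_{a,\mu}$. Then $\mu\chi=J_a+P\mathcal L\chi$. We consider three regions.

*The region $\mathcal S>\mu\Gamma$.* Here the norm $\|\cdot\|_-$ of $\mu\chi$ is at most $\Gamma^{-1/2}\|\chi\|_\mu$, which is negligible.

*The region $\mathcal S<\mu/\Gamma$.* Here all momenta are at most $r=C\sqrt{\mu/\Gamma}$. Both $\chi$ and $P\mathcal L\chi$ have degree at least two, so each splitting or merger involved leaves some particle untouched. Hence $P\mathcal L\chi=P\mathcal L\chi^{[r]}$ on this region. By Lemmas 3.1(c) and 4.3(b), this is negligible. So $\mu\chi$ equals $J_a$ here, up to a negligible vector.

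*The band $\mu/\Gamma\le\mathcal S\le\mu\Gamma$.* The part of $\mu\chi$ that contains a slow particle has norm at most
$$\Gamma^{1/2}\|\chi^{[\sqrt{\mu_0}]}\|_\mu\le\tau^C\Gamma^{-1},$$
so it is negligible. The part of degree above $N/2$ is a boundary term. Call the remainder $\rho_k$. By Lemma 4.3(a),
$$\|\rho_k\|_-\le\|J_a\|_-+\|\mathcal L\chi\|_-\lessapprox T^{3/4}.$$

Now set
$$V_a'=\frac1\ell\sum_k1_{\{\mathcal S<\mu_k/\Gamma\}}J_a,\qquad V_a''=\frac1\ell\sum_k\rho_k .$$
The bands are disjoint, so $\|V_a''\|_-^2\lessapprox T^{3/2}/\ell\le T^{3/4}$. The difference $V_a'-J_a^{\rm lo}$ is supported on $\{c\mu_0\le\mathcal S\le\mu_\ell\}$. Its squared norm is therefore at most $C\log(\mu_\ell/\mu_0)\lessapprox\ell$. ∎

For $\lambda\in I_T$, put $W_\lambda=V_a-\lambda\bar\chi_a$. Averaging the corrector equations gives
$$
\chi_{a,\lambda}=\bar\chi_a+\mathcal R_\lambda W_\lambda .\tag{5.1}
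$$
By Lemma 5.1,
$$
\|W_\lambda\|_\star+\|J_a^{\rm lo}\|_\star\lessapprox T^{-1/4}h^{1/2}=T^{3/16},\qquad \|W_\lambda-J_a^{\rm lo}\|_\star\lessapprox T^{1/8}.\tag{5.2}
$$

**Corollary 5.2.** For slow $a$ and $\lambda,\lambda'\in I_T$,
$$
\lambda\|\chi_{a,\lambda}\|^2+\big\|\mathcal S^{1/2}(\chi_{a,\lambda}-\chi_{a,\lambda'})\big\|^2\lessapprox T^{3/8},\qquad |D_a(\lambda)-D_a(\lambda')|\lessapprox T^{7/16}.
$$

*Proof.* By (5.1), (5.2) and Proposition 4.2, $\|\chi_{a,\lambda}-\bar\chi_a\|_\lambda\lessapprox T^{3/16}$. Also $\lambda\|\bar\chi_a\|^2$ is negligible. This gives the first bound. Since $\|\mathcal S^{1/2}\bar\chi_a\|\lessapprox T^{1/4}$, it also gives
$$D_a(\lambda)=d_a+\|\mathcal S^{1/2}\bar\chi_a\|^2+\tilde O(T^{7/16}),$$
and the main term does not depend on $\lambda$. ∎

Define $\delta_b=D_b(|p_b|^2)$. Suppose that $Te^{-T}\le|p_b|^2\le\mu_0$. The masses between $|p_b|^2$ and $\mu_\ell$ are covered by a bounded number of overlapping intervals $I_{T'}$ with $T'=T+O(h)$, and $b$ is slow for each of them. Corollary 5.2 then gives
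$$
\bar D_b=\delta_b+\tilde O(T^{7/16}).\tag{5.3}
$$

### 5.2 Two slow particles

On polynomials in slow particles, define $\bar{\mathcal S}=\sum_b\bar D_b|p_b|^2z_b\partial_b$. Terms with $p_b=0$ are omitted here and below.

**Proposition 5.3.** For slow $a$ and $\lambda\in I_T$,
$$
\langle J_a^{\rm lo},\mathcal R_\lambda J_a^{\rm lo}\rangle=\langle J_a^{\rm lo},(\lambda+\bar{\mathcal S})^{-1}J_a^{\rm lo}\rangle+\tilde O(T^{5/16}).
$$

*Proof.* Let $w=(\lambda+\bar{\mathcal S})^{-1}J_a^{\rm lo}$. For each $b$, let $c=c(b)$ be the particle with $b\oplus c=a$. Then $|p_b|\partial_bw=\beta_bz_c$, where $\beta_b=0$ unless $b$ and $c$ are slow, and
$$|\beta_b|\le\frac{2|p_b|}{L\,(\lambda+\bar D_b|p_b|^2)} .$$
Consequently
$$
\sum_b\beta_b^2\lessapprox\frac hT,\qquad \frac1L\sum_b|\beta_b|\le C\sqrt{\mu_0}.\tag{5.4}
$$

Consider the two-scale expansion
$$U=w+\sum_b\beta_b\,\bar\chi_b\,z_c .$$
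The operators $\mathcal S$ and $\mathcal A_+$ are derivations. Hence
$$\mathcal Lw=-\mathcal Sw+\sum_b\beta_bJ_bz_c+\mathcal A_-w,$$
and
$$\mathcal L(\bar\chi_bz_c)=(\mathcal L\bar\chi_b)z_c+\bar\chi_b\,\mathcal Lz_c+[\mathcal A_-,z_c]\bar\chi_b .$$
Insert the average of (2.4) for $\mathcal L\bar\chi_b$. The currents $J_b$ cancel, and the terms of degree one in (2.4) turn $\mathcal S$ into $\bar{\mathcal S}$. The projection $P$ removes $\mathcal A_-w$. Up to boundary terms, we obtain
$$
P(\lambda-\mathcal L)PU=J_a^{\rm lo}-P\sum_b\beta_bV_bz_c+P\sum_b\beta_b\Big(\lambda\bar\chi_bz_c-\bar\chi_b\,\mathcal Lz_c-[\mathcal A_-,z_c]\bar\chi_b\Big).\tag{5.5}
$$

The three terms in the last sum are negligible.

- For the first, use Lemma 2.1(a) and the fact that $\lambda\bar\chi_b$ is negligible.
- For the second, $\|\mathcal Lz_c\|_-\le C\sqrt{T\mu_0}$. Lemma 2.1(a) bounds the sum by $\tau^C\sqrt{\mu_0/\mu_1}$.
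- For the third, $[\mathcal A_-,z_c]=-L^{-1}\sum_{c'}v(c,c')z_{c\oplus c'}\partial_{c'}$ and $|v(c,c')|\le2|p_{c\oplus c'}|$. By Lemma 2.1(b) and (5.4), the sum has norm at most $CNL^{-1}\sum_b|\beta_b|\,\|\bar\chi_b\|\le\tau^C\sqrt{\mu_0/\mu_1}$.

It remains to consider $e=\sum_b\beta_bV_bz_c$. By Lemmas 5.1 and 2.1(a), we may replace $V_b$ by $V_b'+V_b''$ at a negligible cost. The result is supported in $\mathcal W$. In Lemma 2.1(a), the binomial coefficient is $3$ for $V_b'$. It can be dropped for $V_b''$, which contains no slow particle. By (5.4),
$$\|e\|_\star\lessapprox T^{-1/4}\,(h/T)^{1/2}\,h^{1/2}=T^{1/8}.$$

Apply $\mathcal R_\lambda$ to (5.5) and pair with $J_a^{\rm lo}$. Since $U-w$ has degree at least three, $\langle J_a^{\rm lo},PU\rangle=\langle J_a^{\rm lo},w\rangle$. By Proposition 4.2 and (5.2), the error is $\tilde O(T^{3/16}\cdot T^{1/8})$. ∎

**Proposition 5.4.** Let $a=(\sigma,p)$, $\tau^{3/4}\le T\le\tau$, and $0<|p|^2\le e^{-T}$. Then
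$$
D_a(e^{-T})=\int_{2e^{-T/2}\le|q|<2e^{-\sqrt\tau/2}}\frac{m_\sigma(\alpha)}{\delta_{(\mathrm f,q)}+\delta_{(\sigma,p-q)}}\,\frac{\mathrm dq}{|q|^2}+\tilde O(T^{7/16}).\tag{5.6}
$$

*Proof.* We first work at an arbitrary scale $T$. Let $\lambda<\lambda'$ lie in $I_T$, with $|p|^2\le\lambda$.

Write $f^\dagger=(-1)^{\mathcal N}f$. This map conjugates $\mathcal R_\lambda$ to its adjoint, preserves all our norms, and fixes $J_a$ and $J_a^{\rm lo}$. Using (5.1) twice,
$$
\langle J_a,\mathcal R_\lambda J_a\rangle=\langle J_a,\bar\chi_a\rangle+\langle\bar\chi_a^\dagger,W_\lambda\rangle+\langle W_\lambda^\dagger,\mathcal R_\lambda W_\lambda\rangle .
$$
The first two terms do not depend on $\lambda$, apart from the negligible quantity $\lambda\langle\bar\chi_a^\dagger,\bar\chi_a\rangle$. By (5.2) and Proposition 4.2, the third equals $\langle J_a^{\rm lo},\mathcal R_\lambda J_a^{\rm lo}\rangle+\tilde O(T^{5/16})$. Proposition 5.3 now gives
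$$
D_a(\lambda)-D_a(\lambda')=\frac1{2L^2}\sum_{\substack{b\oplus c=a\\ b,c\ \rm slow}}\frac{v^2}{|p|^2}\Big(\frac1{\lambda+\Sigma}-\frac1{\lambda'+\Sigma}\Big)+\tilde O(T^{5/16}),
$$
where $\Sigma=\bar D_b|p_b|^2+\bar D_c|p_c|^2$.

Each of the following changes costs $O(1)$:

- restricting the sum to $2\sqrt\lambda\le|q|<2\sqrt{\lambda'}$;
- replacing the bracket by $1/\Sigma$ on this range;
- dropping the error in (2.3) and replacing $|p-q|$ by $|q|$.

By (5.3), replacing $\bar D$ by $\delta$ costs $\tilde O(h\,T^{7/16}/T)=\tilde O(T^{5/16})$. So $D_a(\lambda)-D_a(\lambda')$ equals the integral in (5.6) over this range of $q$, up to $\tilde O(T^{5/16})$.

Now sum over consecutive intervals, from the mass $e^{-\sqrt\tau}$ down to $e^{-T}$. At scale $T'$, an interval has logarithmic length of order $T'^{\,7/8}$ and error $\tilde O(T'^{\,5/16})$. The errors add up to $\tilde O(T^{7/16})$. The initial value is $D_a(e^{-\sqrt\tau})\lessapprox\tau^{1/4}\le T^{7/16}$. ∎

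### 5.3 Solving the flow equation

Equation (5.6) allows the coefficients to depend on the momentum in an arbitrary way. The next argument shows that they do not, to leading order.

**Proposition 5.5.** Uniformly over $a=(\sigma,p)$ with $0<|p|^2\le1/t$,
$$D_a(1/t)=g_\sigma(t^{-1/2})\,\big(1+O(1/\log\tau)\big).$$

*Proof.* Set $T_q=\log|q|^{-2}$ and
$$y_a(T)=\frac{D_a(e^{-T})}{g_\sigma(e^{-T/2})},\qquad y_{(\sigma,q)}=y_{(\sigma,q)}(T_q).$$
By Proposition 4.1, all these quantities lie in $[1/M_*,M_*]$ with $M_*=(\log\tau)^C$. By (3.2), equation (5.6) becomes
$$
y_a(T)=\int\Psi_\sigma\big(y_{(\mathrm f,q)},y_{(\sigma,p-q)}\big)\,\pi_{a,T}(\mathrm dq)+O(\tau^{-1/30}),\tag{5.7}
$$
where
$$\Psi_{\mathrm f}(x,y)=\frac2{x+y},\qquad\Psi_{\mathrm t}(x,y)=\frac{1+\zeta}{x+\zeta y}.$$
Here $\pi_{a,T}$ is the probability measure proportional to $m_\sigma(\alpha)|q|^{-2}g_{\mathrm f}(|q|)^{-1}\mathrm dq$ on the range of (5.6). It has two properties.

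1. $\pi_{a,T}(T_q\le T')\le C\sqrt{T'/T}$.
2. Let $T/16\le T'\le T/4$. If a set contains half of the shell $\{T'\le T_q\le2T'\}$, measured by $\mathrm dq/|q|^2$, then its $\pi_{a,T}$-measure is at least $c$. This holds because $m_\sigma$ is small only on a small set of angles.

Put $T_j=\tau^{3/4}(\log\tau)^{C'j}$. Let $M_j\ge1$ be the supremum of $y_a(T)^{\pm1}$ over $T_j\le T\le\tau$ and $0<|p_a|^2\le e^{-T}$. Fix $j$, write $M=M_j$ and $\gamma=(M-1)/(M+1)$, and suppose that $\gamma\ge1/\log\tau$. We claim that
$$
M_{j+1}\le M(1-c\gamma).\tag{5.8}
$$

Choose $C'$ large. By property 1, at scales $T\ge T_{j+1}/4$ the momenta with $T_q\le2T_j$ affect (5.7) by $o(\gamma/M)$. So does the error term in (5.7). For all other $q$, both arguments of $\Psi_\sigma$ lie in $[1/M,M]$, and so does its value.

Call a number *$c$-low* if it is at most $M(1-c\gamma)$, and *$c$-high* if it is at least $M^{-1}(1+c\gamma)$. Every positive number is $\frac12$-low or $\frac12$-high. If $x$ is $c$-low, then $\Psi_\sigma(x,y)$ is $\frac c6$-high, and the same holds with low and high exchanged. Combining this with property 2 gives the following rule. If $y_{(\mathrm f,q)}$ is $c$-low on half of a shell as in property 2, then every $y_a(T)$ is $c'$-high, and again low and high may be exchanged.

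Let $T_{j+1}\le T\le\tau$. On half of the shell $T/16\le T_q\le T/8$, the values $y_{(\mathrm f,q)}$ are $\frac12$-low, or on half of it they are $\frac12$-high. Assume the former, the other case being symmetric. By the rule, $y_a(T'')$ is $c'$-high for all $T''\in[T/4,T]$ and all admissible $a$. In particular $y_{(\mathrm f,q)}$ is $c'$-high on the whole shell $T/4\le T_q\le T/2$. By the rule again, $y_a(T)$ is $c''$-low. So $y_a(T)$ is both high and low, which proves (5.8).

Since $M_0\le M_*$, we reach $\gamma<1/\log\tau$ after $j=O(\log\log\tau)$ steps. For such $j$ we still have $T_j\le\tau$. Taking $T=\tau$ finishes the proof. ∎

## 6 The superdiffusive Central Limit Theorem

In this section $T$ is defined by $Te^{-T}=1/t$. Thus $T\sim\tau$ and $[1/t,\tau^4/t]\subset I_T$. Note that $g_{\mathrm t}(t^{-1/2})\sim D_{\rm eff}(t)$ and $g_{\mathrm f}(t^{-1/2})\sim\zeta^{-1}D_{\rm eff}(t)$.

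### 6.1 Relaxation of one particle and finite-dimensional distributions

*Proof of Theorem 1.3.* Let $a=(\sigma,p)$ with $0<|p|^2\le R/(tD_{\rm eff}(t))$. For the tracer, $p$ may be any vector of $\mathbb R^2$ in this range. Put $\lambda=1/t$, $\chi=\chi_{a,\lambda}$ and $\Phi=z_a+|p|\chi$. By (2.4), up to a boundary term,
$$\big(\mathcal L+D_a(\lambda)|p|^2\big)\Phi=\big(\lambda+D_a(\lambda)|p|^2\big)\,|p|\,\chi .$$
Corollary 5.2 gives $|p|\,\|\chi\|\lessapprox\tau^{-1/4+3/16}=\tau^{-1/16}$, with a constant depending on $R$. Proposition 5.5 gives $D_a(\lambda)|p|^2\le C_R/t$.

Dynkin's formula applies to the polynomial $\Phi$, and $P_s$ is a contraction. Hence
$$
\sup_{s\le t}\big\|P_sz_a-e^{-D_a(\lambda)|p|^2s}z_a\big\|\longrightarrow0 .\tag{6.1}
$$
Pair this with $z_a$ and use Proposition 5.5. ∎

For the tracer, (6.1) says that $\mathbf E[e^{\iota p\cdot X_s}\mid u_0]-e^{-D_{\rm eff}(t)|p|^2s}$ tends to zero in $L^2$. Since $\eta$ is stationary and Markov, the same holds for any later increment of $X$ conditioned on the past. Conditioning successively, we obtain the convergence of the finite-dimensional distributions in Theorem 1.2, in the conditional form stated there.

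### 6.2 The mean square displacement

*Proof of Theorem 1.1.* Fix a unit vector $e$. With $t$ and $L$ fixed, let $p\to0$ along $e$ in the sector of $a=(\mathrm t,p)$. Acting on the functions $F(\eta)$, the truncated generator is a matrix that depends continuously on $p$. Also $J_a$ corresponds to $\iota\,e\cdot\eta(0)$.

So $\chi_{a,\lambda}$ converges to $\iota\psi_\lambda$, where $\psi_\lambda$ is a real polynomial in $\eta$. By (2.4), $(\lambda-\mathcal L)\psi_\lambda=e\cdot\eta(0)$ up to a boundary term. The bounds of Corollary 5.2 and Proposition 5.5 pass to the limit.

The process
$$
M_s^\lambda=e\cdot X_s+\psi_\lambda(\eta_s)-\psi_\lambda(\eta_0)-\int_0^s\big(e\cdot\eta_r(0)+\mathcal L\psi_\lambda(\eta_r)\big)\,\mathrm dr
$$
is a continuous martingale with stationary increments. The expected covariation of $e\cdot X$ and $\psi_\lambda(\eta)$ vanishes, because spatial derivatives have mean zero. Therefore
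$$
\mathbf E(M^\lambda_s)^2=2s\big(\kappa+\langle\psi_\lambda,\mathcal S\psi_\lambda\rangle\big),\qquad
\mathbf E(M_s^\lambda-M_s^{\lambda'})^2=2s\,\|\mathcal S^{1/2}(\psi_\lambda-\psi_{\lambda'})\|^2 .
$$

Let $M=M^{1/t}$. By Corollary 5.2 and Proposition 5.5, $\mathbf EM_s^2=2sD_{\rm eff}(t)(1+o(1))$.

Let $t\tau^{-4}\le s\le t$. The integrand in $M^{1/s}$ is $\psi_{1/s}/s$ up to a boundary term, so the $L^2$ norm of $e\cdot X_s-M_s^{1/s}$ is at most $3\|\psi_{1/s}\|+o(1)$. Applying Corollary 5.2 to this term and to $M^{1/s}-M$, we get
$$
\mathbf E(e\cdot X_s-M_s)^2\lessapprox s\,\tau^{3/8}.\tag{6.2}
$$
Since $\tau^{3/8}$ is smaller than $D_{\rm eff}(t)$ by a power of $\tau$, taking $s=t$ and summing over two orthogonal directions proves the theorem. ∎

### 6.3 Tightness

*Proof of Theorem 1.2.* It remains to prove tightness of each coordinate $e\cdot X$. Choose $j_0$ such that $t'=2^{-j_0}t$ lies in $[t\tau^{-3},2t\tau^{-3}]$.

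*Comparison with the martingale on a grid.* The process $Y=e\cdot X-M$ has stationary increments. Dyadic chaining and (6.2) give
$$
\Big\|\max_{k\le2^{j_0}}|Y_{kt'}|\Big\|_{L^2}\le\sum_{j=0}^{j_0}\big(2^j\,\mathbf EY_{2^{-j}t}^2\big)^{1/2}\lessapprox\sqrt t\,\tau^{3/16}.
$$

*Oscillation between grid points.* We use the forward–backward martingale decomposition [LZ88]. Let $f=(1/t'+\mathcal S)^{-1}\big(e\cdot\eta(0)\big)$. This function is linear in $\eta$, and
$$\|f\|^2/t'+\langle f,\mathcal Sf\rangle\le C\tau .$$
The time reversal of $\eta$ has generator $-\mathcal S-\mathcal A$. So $2\int_0^s\mathcal Sf(\eta_r)\,\mathrm dr$ is the sum of increments of the forward and backward Dynkin martingales of $f$.

The rate of their quadratic variation is a constant plus the squared norm of a Gaussian vector, and has mean $2\langle f,\mathcal Sf\rangle$. Since $e\cdot\eta(0)=f/t'+\mathcal Sf$, the Burkholder–Davis–Gundy inequality gives
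$$\big\|\sup_{s\le t'}|e\cdot X_s|\big\|_{L^4}\le C\sqrt{t'\tau}.$$
There are at most $\tau^3$ grid intervals. The largest oscillation of $e\cdot X$ over one of them therefore has $L^4$ norm at most $C\sqrt t\,\tau^{-1/4}$.

Both of these bounds are $o\big(\sqrt{tD_{\rm eff}(t)}\big)$. So it suffices to prove tightness of $\tilde M_s=M_{st}/\sqrt{2tD_{\rm eff}(t)}$.

*Tightness of the martingale.* We follow an argument of Aldous [Al89]. For fixed $\delta>0$, the variable $\tilde M_\delta$ is bounded in $L^2$. By (6.2) and Section 6.1, it converges in law to $\sqrt\delta Z$, with $Z$ standard Gaussian. Doob's inequality for the submartingale $(|\tilde M|-\epsilon)_+$ gives
$$
\limsup_{t\to\infty}\mathbf P\Big(\sup_{s\le\delta}|\tilde M_s|>2\epsilon\Big)\le\epsilon^{-1}\,\mathbf E\big(\sqrt\delta|Z|-\epsilon\big)_+ .
$$
The right-hand side is $o(\delta)$ as $\delta\to0$. Since $\tilde M$ has stationary increments, a union bound over $\lceil1/\delta\rceil$ intervals proves tightness. ∎
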